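\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\CH}{\overline{CH}{}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\bigskip\noindent{\em Proof.}\ }
\title{Gorenstein Biliaison and Rational Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be any normal arithmetically Cohen--Macaulay projective scheme. In every
codimension $c\ge 3$ we classify the subschemes of $X$ up to Gorenstein biliaison
on $X$. There are two independent invariants: the deficiency complex, which for a
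curve amounts to the Rao module, and a class in a Grothendieck group. In
particular, when $\dim X\ge 3$, biliaison of zero-schemes is rational equivalence
modulo hyperplane sections of curves. As applications we decide when the theorems
of Gaeta and Rao hold on $X$, and we determine the biliaison classes on scrolls,
Segre varieties and Veronese varieties.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Two theorems describe liaison in codimension two in projective space. By the
theorem of Ap\'ery, Gaeta and Peskine--Szpiro \cite{PS}, the arithmetically
Cohen--Macaulay (ACM) subschemes form a single class. By Rao's theorem \cite{R},
the even liaison class of a curve in $\PP^3$ is determined by its Rao module. We
refer to \cite{M} for the general theory.

In higher codimension one uses Gorenstein liaison \cite{KMMNP}, or the finer
relation of Gorenstein biliaison \cite{GDB}, and asks whether the two theorems
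survive \cite[Problems 2.1, 2.2]{H}. The first has been extended to special
classes, among them determinantal schemes \cite{KMMNP}, \cite{GDB} and
arithmetically Gorenstein schemes \cite{CDH}. Recently Somasundaram \cite{So}
proved that ACM subschemes of $\PP^n$ of dimension at most one, and those defined
by monomials, are in the Gorenstein liaison class of a complete intersection.

Casanellas and Hartshorne \cite{CH} studied these questions for biliaison inside a
fixed normal ACM scheme $X$. In codimension two they translated them into
properties of the ACM sheaves on $X$, and obtained answers for some varieties whose
ACM sheaves can be listed. They also suggested that codimension two on
hypersurfaces might shed light on codimension three.

Here we solve the classification problem for every normal ACM scheme $X$ and every
codimension $c\ge 3$. To a subscheme $V$ we attach its deficiency complex
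$\Delta(V)$ and a class $[V]$ in an abelian group $K^c(X)$. Theorem $(4.1)$ says
that these determine the Gorenstein biliaison class of $V$ on $X$, and Theorem
$(4.5)$ says which pairs occur. The scheme $X$ need not be arithmetically
Gorenstein, so that ordinary linkage on $X$ may not be available. Nothing is
assumed about the singularities of $V$.

The group $K^c(X)$ is built from the Chow groups of $X$ modulo the hyperplane
class $H$ $(5.1)$. If $n=\dim X\ge 3$, the biliaison classes of zero-schemes are in
one-to-one correspondence with $CH_0(X)/H\cdot CH_1(X)$ $(5.3)$. On a nonsingular
complex hypersurface of degree $d$ there is one such class for $d\le n+1$, and
there are infinitely many otherwise $(5.4)$. On the $e$-uple embedding of $\PP^n$
the ACM subschemes of codimension $c\ge 3$ form exactly $e^{n-c+1}$ classes
$(6.3)$. On $\PP^n$ itself and on nonsingular rational normal scrolls the group
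vanishes, so both classical theorems hold $(6.1)$. The bound $c\ge 3$ cannot be
lowered $(6.4)$.

The proof follows the suggestion of \cite{CH}. We put the two given schemes on a
normal complete intersection $Z$ in $X$, where they have codimension two, and apply
the criterion \cite[3.1]{CH}. Reductions to codimension two were used for liaison
in \cite[7.1]{CDH} and \cite{So}. The main point here is that we need no knowledge
of all the ACM sheaves on $Z$. The equality of the invariants involves only
finitely many modules, and we can choose $Z$ afterwards so that their syzygies are
filtered by rank one ACM sheaves $(3.4)$.

Section 1 defines the invariants, and Section 2 constructs complete intersections.
Section 3 explains the choice of $Z$. The main theorems are proved in Section 4 and
applied in Sections 5 and 6.

\section{Biliaison and its invariants}

We work over an algebraically closed field $k$ of any characteristic. Throughout,
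$X\subseteq\PP^N$ is a normal ACM scheme of dimension $n\ge 1$. Its homogeneous
coordinate ring $R$ is a normal Cohen--Macaulay (CM) domain. By a {\em subscheme of
codimension} $c$ we mean a nonempty closed subscheme $V$ of pure codimension $c$
without embedded components. We write $R_V=R/I_V$.

Ideals and elements are homogeneous. Except in injective resolutions, modules are
graded and finitely generated, and maps have degree zero. The codimension of a
module is the height of its annihilator, and $\cM^p$ is the category of $R$-modules
of codimension $\ge p$. The zero module counts as CM of every codimension. We write
MCM for maximal Cohen--Macaulay, and $D^b(R)$ for the bounded derived category of
$R$-modules.

\head{Definition.} Two subschemes $V,V'$ of codimension $c$ differ by an {\em
elementary biliaison on} $X$ if they lie on an ACM subscheme $Y\subseteq X$ of
codimension $c-1$ and ${\mathcal I}_{V',Y}\cong{\mathcal I}_{V,Y}(-m)$ for some
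$m\in\ZZ$. In the language of generalized divisors this says $V'\sim V+mH$ on $Y$
\cite[2.4]{GDB}. These steps generate the relation of {\em biliaison on} $X$. If we
require each $Y$ to be generically Gorenstein, we get {\em Gorenstein biliaison},
or $G$-{\em biliaison}, {\em on} $X$.

\bigskip
Since $I_{V,Y}=I_V/I_Y$ has depth $\ge 2$, the isomorphism of sheaves above is the
same as an isomorphism of modules $I_{V',Y}\cong I_{V,Y}(-m)$.

Let $\omega_R$ be the canonical module and let $D=R\Hom_R(-,\omega_R)$, a duality
of $D^b(R)$. We recall some consequences of local duality. For any module $M$ we
have $H^i(DM)\in\cM^i$, and a prime of height $i$ is associated to $M$ if and only
if it is in the support of $H^i(DM)$. If $M\in\cM^p$, then $H^i(DM)=0$ for $i<p$,
and $M$ is CM of codimension $p$ if and only if also $H^i(DM)=0$ for $i>p$.

\head{Definition.} Fix $c$. The {\em deficiency complex} of $M\in\cM^c$ is
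$\Delta(M)=\tau_{\ge c+1}DM$, and we put $\Delta(V)=\Delta(R_V)$.

\bigskip
This is the truncated dualizing complex, which was brought into liaison theory by
Schenzel \cite{Sch}. Its cohomology modules are dual to the modules
$H^i_*({\mathcal I}_V)$ for $1\le i\le\dim V$. Thus $\Delta(V)=0$ if and only if
$V$ is ACM, and for a curve $\Delta(V)$ carries the same information as the Rao
module.

\head{Definition.} Let $G(\cM^p)$ be the Grothendieck group of $\cM^p$, let $h$ be
the operator $[M]\mapsto[M(1)]$, and put $G^p=G(\cM^p)/(1-h)G(\cM^p)$. We define
\[
K^c(X)=\mbox{image of } G^c\rightarrow G^{c-1},
\]
and we write $[V]$ for the class of $R_V$ in $K^c(X)$.

\bigskip
If $g_1,\dots,g_c$ is a regular sequence, the class of $R/(g_1,\dots,g_c)$ is zero,
being the difference of two twists of $R/(g_1,\dots,g_{c-1})$.

\head{Proposition 1.1.} {\em If $V$ and $V'$ are equivalent for biliaison on $X$,
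then $[V]=[V']$, and $\Delta(V)$ is isomorphic to a twist of $\Delta(V')$.}

\pf It suffices to treat one elementary biliaison. The sequence
$0\to I_{V,Y}\to R_Y\to R_V\to 0$ gives $[V]=[R_Y]-[I_{V,Y}]$ in $G^{c-1}$. Since
$DR_Y$ has cohomology only in degree $c-1$, it also gives
$\Delta(V)\cong\tau_{\ge c+1}((DI_{V,Y})[-1])$. The same formulas hold for $V'$,
and $I_{V',Y}$ is a twist of $I_{V,Y}$.

\head{Remark 1.2.} We will use two standard facts about change of rings.

a) Let $\fb$ be an ideal. By the Artin--Rees lemma, the bounded derived category of
modules killed by a power of $\fb$ is equivalent to the full subcategory of
$D^b(R)$ of complexes whose cohomology is killed by a power of $\fb$. (See
\cite[1.15]{Ke}; the graded case has the same proof.) Hence each such complex comes
from $D^b(R/\fb^t)$ for some $t$. Also, two objects of $D^b(R/\fb)$ that become
isomorphic in $D^b(R)$ are already isomorphic in some $D^b(R/\fb^t)$.

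b) Compute $DM$ as $\Hom_R(M,I^\bullet)$, where $I^\bullet$ is a fixed graded
injective resolution of $\omega_R$. If $\fb M=0$, this is a complex of
$R/\fb$-modules. If $M$ is a module over a CM quotient $C$ of $R$ of codimension
$p$, adjunction identifies $(DM)[p]$ with $D_CM=R\Hom_C(M,\omega_C)$ in $D^b(C)$.

\section{Complete intersections}

In this section $2\le p\le n$. The first two lemmas are Bertini theorems of the
kind found in \cite{AK}. They rest on the following observation, valid in every
characteristic. If $\fa$ is an ideal and $t\gg0$, then $\fa_t$ maps onto
${\mathcal O}_X(t)\otimes{\mathcal O}_x/{\mathfrak m}_x^2$ at every closed point
$x\notin V(\fa)$.

\head{Definition.} A prime $\fp$ is {\em regular} if $R_\fp$ is a regular local
ring. An ideal $\fa$ is $p$-{\em tame} if it has height $\ge p$, and each prime
$\fp\supseteq\fa$ of height $p$ is regular, with $(R/\fa)_\fp$ of embedding
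dimension $\le 1$.

\head{Lemma 2.1.} {\em Let $\fa$ be $p$-tame, and let $f\in\fa_t$ be general, with
$t\gg0$. Then $f$ defines a normal {\em ACM} scheme, and $\fa/(f)$ is $(p-1)$-tame
in $R/(f)$.}

\pf For each of the finitely many primes $\fp\supseteq\fa$ of height $p$ we have
$\fa_\fp\not\subseteq\fp^2R_\fp$, because $p\ge2$. So a general $f$ is a regular
parameter at each of them, and $R/(f)$ is regular there. This gives the second
statement.

The hypersurface is ACM, and it is nonsingular outside $V(\fa)\cup\Sing X$. This
set has codimension $\ge2$ in $X$, so by Serre's criterion we need only examine its
points of codimension two, which are finite in number. Those in $V(\fa)$ occur only
for $p=2$, and have just been treated. The others do not lie on a general
hypersurface from $\fa_t$.

\head{Lemma 2.2.} {\em Let $F$ be a free module of rank $p$, let $\fa$ be an ideal
of height $\ge p$, and let $\fa F\subseteq P\subseteq F$ be a submodule. Assume
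$P\not\subseteq\fp F$ for each prime $\fp\supseteq\fa$ of height $p$. Let
$\Sigma\ne X$ be a closed subset. Then for $t\gg0$ the coordinates of a general
element of $P_t$ form a regular sequence, which defines a reduced scheme with no
component in $\Sigma$.}

\pf We may assume $\Sing X\subseteq\Sigma$. Let $W$ be the zero scheme of a general
element. By the observation above and a dimension count, $W$ is nonsingular of
codimension $p$ outside $V(\fa)\cup\Sigma$, and $W\cap(\Sigma\setminus V(\fa))$ has
codimension $\ge p+1$ in $X$. By the hypothesis on $P$, the set $W\cap V(\fa)$ also
has codimension $\ge p+1$. Every component of $W$ has codimension $\le p$, so its
generic point lies outside $V(\fa)\cup\Sigma$. Thus $W$ is a generically reduced
complete intersection in $X$, and hence reduced.

\head{Definition.} A {\em CI-extension} in codimension $p$ is an inclusion
$J\subseteq J'$ of modules in $\cM^p$ whose quotient is zero or is a twist of
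$R/(g_1,\dots,g_p)$ for a regular sequence $g_1,\dots,g_p$.

\bigskip
In this situation $\tau_{\ge p+1}DJ'\cong\tau_{\ge p+1}DJ$. In particular, $J$ is
CM of codimension $p$ if and only if $J'$ is. The use of such extensions to reach a
cyclic module goes back to Smoke \cite{Sm}. We need a version that controls the new
components. Recall that a module is {\em uniserial} if its submodules are totally
ordered.

\head{Lemma 2.3.} {\em Let $J\in\cM^p$ be generated by $m\ge2$ elements.}
\begin{itemize}
\item[a)] {\em There is a CI-extension $J\subseteq J'$ with $J'$ generated by $m-1$
elements.}
\item[b)] {\em Assume $J_\fp$ is uniserial for every prime $\fp$ of height $p$, and
let $\Sigma\ne X$ be a closed subset containing the support of $J$. Then the
complete intersection in {\em a)} can be taken reduced, with no component in
$\Sigma$. The module $J'$ is then again uniserial at every prime of height $p$.}
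\end{itemize}

\pf Let $e_1,\dots,e_m$ be generators, of degrees $d_1,\dots,d_m$, and let $\fa$ be
the annihilator of $J$. In $F=R(d_1)\oplus R(d_2)\oplus R^{p-2}$ consider
\[
P=\{(g_1,\dots,g_p)\ :\ g_2e_1=g_1e_2,\quad g_3,\dots,g_p\in\fa\}.
\]
Since $\fa F\subseteq P$, for $t\gg0$ there is an element of $P_t$ that is a
regular sequence. Let $I$ be the ideal it generates. The assignment
$g_1\mapsto e_1$, $g_2\mapsto e_2$, and $g_i\mapsto0$ for $i\ge3$, respects the
Koszul relations, so it defines a map $I(t)\to J$. Pushing out $I(t)\subseteq R(t)$
along this map gives
\[
0\rightarrow J\rightarrow J'\rightarrow (R/I)(t)\rightarrow 0.
\]
If $e\in J'$ is the image of $1$, then $e_1=g_1e$ and $e_2=g_2e$. So
$e,e_3,\dots,e_m$ generate $J'$.

In case b), one of $e_1,e_2$ is a multiple of the other in $J_\fp$. Hence
$P\not\subseteq\fp F$, and we can choose the sequence by $(2.2)$. At a prime of
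height $p$, the module $J'$ then either agrees with $J$ or has length one.

\section{Layered syzygies}

\noindent{\bf Definition.} Let $A$ be the coordinate ring of a normal ACM scheme.
Following \cite{CH}, we call an $A$-module {\em layered} if it has a finite
filtration whose factors are MCM modules of rank one. An $A$-module $J$ {\em has a
layered syzygy over} $A$ if there is an exact sequence $0\to E\to F\to J\to 0$ with
$F$ free and $E$ layered.

\bigskip
We quote the half of the criterion of Casanellas and Hartshorne that we need. It is
stated for sheaves in \cite{CH}, and the form below follows by sheafifying.

\head{Theorem 3.1 \cite[3.1]{CH}.} {\em Let $V,V'$ be subschemes of codimension two
of a normal {\em ACM} scheme $Z$ with coordinate ring $A$. Suppose there are exact
sequences of $A$-modules
\[
0\to E\to N\to I_{V,Z}(a)\to 0,\qquad 0\to E'\to N\to I_{V',Z}(a')\to 0,
\]
where $E$ and $E'$ are layered, with the same rank one factors up to order and
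twist. Then $V$ and $V'$ are equivalent for $G$-biliaison on $Z$.}

\bigskip
For the rest of this section, $B$ is the coordinate ring of a normal ACM scheme of
dimension $\ge3$. All CI-extensions are taken over $B$, in codimension two. The
next lemma depends on that codimension: on a hypersurface, such a complete
intersection has an ideal with two generators, whose syzygy again has rank one.

\head{Lemma 3.2.} {\em Let $A=B/(f)$ be normal, and let $J\subseteq J'$ be a
CI-extension of modules killed by $f$. Then $J$ has a layered syzygy over $A$ if
and only if $J'$ has one.}

\pf After a twist we may assume $J'/J=B/(g_1,g_2)=A/L$, where $L=(g_1,g_2)A$. Since
$A/L$ is CM of codimension one in $A$, the ideal $L$ is MCM of rank one. So is the
kernel $L'$ in
\[
0\rightarrow L'\rightarrow A(-\deg g_1)\oplus A(-\deg g_2)\rightarrow L\rightarrow0.
\]
If $E$ is a layered syzygy of $J$, the horseshoe lemma gives a syzygy of $J'$ that
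is an extension of $L$ by $E$.

Conversely, let $0\to E'\to F\to J'\to0$ be exact, with $F$ free and $E'$ layered.
The inverse image $P\subseteq F$ of $J$ is the kernel of a surjection $F\to A/L$,
so it is the direct sum of $L$ and a free module. Hence there is an exact sequence
$0\to L'\to F_1\to P\to0$ with $F_1$ free. The kernel of the composite surjection
$F_1\to P\to J$ is an extension of $E'$ by $L'$, and so is layered.

\head{Lemma 3.3.} {\em Let $A_0=B/(f_0)$ be normal, and let $J$ be an $A_0$-module
that is {\em CM} of codimension one. Then there is a chain of CI-extensions of
$A_0$-modules
\[
J=J_0\subseteq J_1'\supseteq J_1\subseteq J_2'\supseteq\dots\subseteq J_m'\supseteq J_m
\]
such that $J_m$ is uniserial at every height one prime of $A_0$.}

\pf Write $J$ as the cokernel of an injection
\[
(\varphi_1,\dots,\varphi_m):E\rightarrow\textstyle\bigoplus_{i=1}^m A_0(a_i).
\]
Then $E$ is MCM of rank $m$, and the $\varphi_i$ form a basis of
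$E^\vee=\Hom(E,A_0)$ over the fraction field. Take $b$ so large that $E^\vee_b$
generates the sheaf associated to $E^\vee(b)$, and choose general elements
$\psi_1,\dots,\psi_m\in E^\vee_b$. Each family
\[
\Phi_i=(\psi_1,\dots,\psi_i,\varphi_{i+1},\dots,\varphi_m)
\]
is again a basis over the fraction field. It therefore embeds $E$ in a free module
of rank $m$, with a torsion cokernel $J_i$.

On the nonsingular locus of $\operatorname{Proj}A_0$ the sheaf associated to $E$ is
locally free. Square matrices of corank $\ge2$ have codimension four, so the general
map $\Phi_m$ has corank $\le1$ at each point of codimension one. At such a point
$J_m$ is a cyclic module over a discrete valuation ring, and hence uniserial.

To compare $J_{i-1}$ and $J_i$, choose a nontrivial homogeneous relation
\[
u\psi_i=v\varphi_i+\sum_{j<i}u_j\psi_j+\sum_{j>i}u_j\varphi_j
\]
over $A_0$. Both $u$ and $v$ are nonzero, since $\Phi_{i-1}$ and $\Phi_i$ are bases.
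Let $\Phi_i'$ be the family $\Phi_i$ with $\psi_i$ replaced by $u\psi_i$, and let
$J_i'$ be its cokernel. Then $\Phi_i'=\Theta\Phi_{i-1}=\Theta'\Phi_i$, where
$\Theta$ and $\Theta'$ are injective maps of free modules that change only the
$i$-th coordinate. Their cokernels are twists of $A_0/(v)$ and $A_0/(u)$. So
$J_{i-1}$ and $J_i$ embed in $J_i'$ with these quotients, each of which is zero or
a complete intersection of codimension two in $B$.

\head{Proposition 3.4.} {\em Let $A_0=B/(f_0)$ be normal, let $T$ be a torsion
$A_0$-module, and let $J^1,\dots,J^s$ be $A_0$-modules that are {\em CM} of
codimension one. Then there is a form $f\in B$, killing $T$ and all the $J^i$, such
that $A=B/(f)$ is normal and every $J^i$ has a layered syzygy over $A$.}

\pf Apply $(3.3)$ to each $J^i$. Prolong each of the resulting chains by repeated
use of $(2.3)$b over $B$, until it ends in a cyclic module. At each use, let
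$\Sigma$ be the union of the singular locus of $\operatorname{Proj}B$, the
hypersurface $V(f_0)$, and all the complete intersections chosen earlier. Every
module in these chains is CM of codimension two over $B$.

Let $\fa\subseteq B$ be the common annihilator of $T$ and of all modules in the
chains. We claim $\fa$ is $2$-tame. Let $\fp\supseteq\fa$ have height two. If
$f_0\in\fp$, the extensions given by $(2.3)$b are isomorphisms at $\fp$, so
$f_0\in\fa_\fp$. Moreover $B_\fp/(f_0)$ is a discrete valuation ring, so $\fp$ is
regular. If $f_0\notin\fp$, then $\fp$ is a minimal prime of exactly one of the new
complete intersections. In that case $\fp$ is regular, and all our modules have
length $\le1$ at $\fp$. This proves the claim.

By $(2.1)$ there is an $f\in\fa$ with $A=B/(f)$ normal. The last module of each
chain is a twist of $A/L$ for some ideal $L$, and $L$ is MCM of rank one. So that
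module has a layered syzygy. Going back along the chain with $(3.2)$, we find that
$J^i$ has one too.

\section{The main theorem}

In this section $3\le c\le n$.

\head{Theorem 4.1.} {\em Let $X$ be a normal {\em ACM} scheme, and let $V,V'$ be
subschemes of codimension $c\ge3$. The following conditions are equivalent.}
\begin{itemize}
\item[(i)] {\em $V$ and $V'$ are equivalent for $G$-biliaison on $X$.}
\item[(ii)] {\em $V$ and $V'$ are equivalent for biliaison on $X$.}
\item[(iii)] {\em $\Delta(V)$ is isomorphic in $D^b(R)$ to a twist of $\Delta(V')$,
and $[V]=[V']$ in $K^c(X)$.}
\end{itemize}

The implication (i) $\Rightarrow$ (ii) is trivial, and (ii) $\Rightarrow$ (iii) is
$(1.1)$. For (iii) $\Rightarrow$ (i) we first treat relations whose components of
codimension $c-1$ are not contained in $\Sing X$. Let
$\cM_{\rm reg}\subseteq\cM^{c-1}$ be the Serre subcategory of modules whose support
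contains no nonregular prime of height $c-1$. It contains $\cM^c$. Put
$G_{\rm reg}=G(\cM_{\rm reg})/(1-h)G(\cM_{\rm reg})$. For nonsingular $X$ this is
just $G^{c-1}$.

The following lemma combines Cohen--Macaulay approximation \cite{AB} with the usual
description of equality in a Grothendieck group.

\head{Lemma 4.2.} {\em Let $M,M'\in\cM^c$ satisfy $\Delta(M)\cong\Delta(M')$ and
$[M]=[M']$ in $G_{\rm reg}$. Then there is a $(c-1)$-tame ideal $\fa$, killing $M$
and $M'$, with the following property. If $C$ is the quotient of $R$ by any regular
sequence of length $c-1$ in $\fa$, there are exact sequences of $C$-modules
\[
0\to T\to U\to M\to0,\qquad 0\to T\to U'\to M'\to0,
\]
in which $U$ and $U'$ have finite filtrations whose factors are {\em MCM} over $C$
and agree up to order and twist.}

\pf We first choose $\fa$. By $(1.2)$ there is a power $\fb$ of the annihilator of
$M\oplus M'$ such that $\Delta(M)\cong\Delta(M')$ in $D^b(R/\fb)$. The relation
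$[M]=[M']$ involves finitely many modules of $\cM_{\rm reg}$. Let $\fa'$ be the
intersection of $\fb$ with their annihilators, and put $\fa=\sqrt{\fa'}\cap\fb$.
Since $\fb$ has height $\ge c$, the ideal $\fa$ is $(c-1)$-tame. By d\'evissage,
the categories of modules over $R/\fa$ and over $R/\fa'$ have the same Grothendieck
group. So for $C$ as in the statement, writing $G(C)$ for the Grothendieck group of
$C$-modules, we have
\[
[M]-[M']\in(1-h)G(C),\qquad \tau_{\ge2}D_CM\cong\tau_{\ge2}D_CM'\ \mbox{ in } D^b(C).
\]

Next we construct the sequences. Note that $H^i(D_CM)=0$ for $i\le0$. Let
$F^\bullet$ be a bounded above complex of free $C$-modules representing the common
truncation, and let $P$ be its subcomplex of terms in degrees $\ge1$. The map
$P\to\tau_{\ge2}D_CM$ is an isomorphism on $H^i$ for $i\ge2$. The obstruction to
lifting it to $D_CM$ is a morphism from $P$ to the module $H^1(D_CM)$ placed in
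degree zero. This vanishes because $P^0=0$. The same holds for $M'$. After adding
to $P$ a free direct summand in degree one, we obtain maps
\[
\alpha:P\rightarrow D_CM,\qquad \alpha':P\rightarrow D_CM'
\]
that are surjective on $H^1$ and bijective on $H^i$ for $i\ge2$.

The cone of $\alpha$ has cohomology only in degree zero, so it is a module $N$. Put
$U=D_CN$ and $T=(D_CP)[-1]$. Dualizing gives a triangle $T\to U\to M\to T[1]$. Now
$T$ is represented by a complex in degrees $\le0$, while $U$ has no cohomology in
negative degrees. The long exact sequence shows that both are modules and that
$0\to T\to U\to M\to0$ is exact. Since $D_CU=N$ is a module, $U$ is MCM. In the
same way $\alpha'$ gives the second sequence, with the same $T$.

It remains to arrange the filtrations. We have $[U]-[U']\in(1-h)G(C)$. By the
resolution theorem, $G(C)$ is also the Grothendieck group of MCM $C$-modules. So in
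the free abelian group on isomorphism classes of MCM modules, $U-U'$ is an integer
combination of expressions $N-N(1)$, and of expressions $N-N'-N''$ coming from
exact sequences $0\to N'\to N\to N''\to0$. Collecting terms of each sign, we get an
isomorphism $U\oplus W\cong U'\oplus W'$, where $W$ and $W'$ have filtrations with
the same MCM factors up to order and twist. Then $U\oplus W$ and $U'\oplus W$ have
such filtrations. We finish by adding $W$ to each of $T$, $U$ and $U'$.

\head{Proposition 4.3.} {\em Suppose $\Delta(V)$ is isomorphic to a twist of
$\Delta(V')$, and $[R_V]=[R_{V'}]$ in $G_{\rm reg}$. Then $V$ and $V'$ lie on a
normal complete intersection $Z$ of codimension $c-2$ in $X$, and are equivalent
for $G$-biliaison on $Z$.}

\pf Put $M=R_V$ and $M'=R_{V'}(m)$, with $m$ chosen so that
$\Delta(M)\cong\Delta(M')$. Take $\fa$ as in $(4.2)$. Using $(2.1)$ repeatedly,
choose $f_1,\dots,f_{c-2}\in\fa$ such that
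\[
B=R/(f_1,\dots,f_{c-3})\qquad\mbox{and}\qquad A_0=B/(f_{c-2})
\]
are normal complete intersections in $R$. Choose $g\in\fa$ with nonzero image in
$A_0$, and apply $(4.2)$ to $C=A_0/(g)$. Let $J^1,\dots,J^s$ be the factors of $U$.
By $(3.4)$ there is a normal ring $A=B/(f)$ such that $f$ kills $U\oplus U'$ and
each $J^i$ has a layered syzygy over $A$. Both sequences of $(4.2)$ are then
sequences of $A$-modules. In particular, $V$ and $V'$ are subschemes of codimension
two of $Z=\operatorname{Proj}A$.

Fix a layered syzygy for each $J^i$, and apply the horseshoe lemma along the two
filtrations. We get
\[
0\to E\to F\to U\to0,\qquad 0\to E'\to F'\to U'\to0,
\]
where $F,F'$ are free of the same rank, and $E,E'$ are layered with the same
factors up to order and twist. Let $P$ and $P'$ be the kernels of $F\to M$ and
$F'\to M'$. As $M$ and $M'$ are cyclic,
\[
P\cong I_{V,Z}\oplus F_1,\qquad P'\cong I_{V',Z}(m)\oplus F_1',
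\]
with $F_1,F_1'$ free of the same rank. Also $P/E\cong T\cong P'/E'$. The fiber
product $N=P\times_TP'$ therefore maps onto $P$ with kernel $E'$, and onto $P'$
with kernel $E$. Projecting to the two ideals gives
\[
0\to E'\oplus F_1\to N\to I_{V,Z}\to0,\qquad
0\to E\oplus F_1'\to N\to I_{V',Z}(m)\to0,
\]
and $(3.1)$ applies.

\bigskip
This proves $(4.1)$ for nonsingular $X$. For the general case we need biliaisons on
ACM schemes with a prescribed component in the singular locus.

\head{Lemma 4.4.} {\em Let $V$ be a subscheme of codimension $c$, let $\fp$ be any
prime of height $c-1$, and let $\Sigma\ne X$ be a closed subset. Then there is a
reduced {\em ACM} subscheme $Y$ of codimension $c-1$ that contains $V$, has
$V(\fp)$ as a component, and has no other component in $\Sigma$.}

\pf We may assume $V(\fp)\subseteq\Sigma$. Let $C$ be the quotient of $R$ by a
regular sequence of length $c-1$ in $\fp$, and write $D'$ for the duality $D$
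followed by the shift $[c-1]$. The complex $K=D'(R/\fp)\in D^b(C)$ has the
following properties.
\begin{itemize}
\item[(1)] $H^i(K)=0$ for $i<0$, and $H^i(K)\in\cM^c$ for $i>0$.
\item[(2)] $H^0(K)$ is supported on $V(\fp)$ and has length one at $\fp$.
\item[(3)] $H^i(D'K)=0$ for $i>0$.
\end{itemize}

Let $K\in D^b(C)$ be any complex with these properties, and suppose $H^i(K)=0$ for
$i>t$, where $t\ge1$. Choose a nonzerodivisor $u\in C$ of positive degree that kills
$H^t(K)$. Each generator of $H^t(K)$ gives a map $C(a_j)[-t]\to K$ that is killed
by $u$, and so factors through $(C/(u))(a_j)[-t]$. Thus we get
\[
\beta:\textstyle\bigoplus_j\,(C/(u))(a_j)[-t]\rightarrow K,
\]
surjective on $H^t$. If $t\ge2$, the cone of $\beta$ has no cohomology above degree
$t-1$ and still satisfies (1) and (2). It satisfies (3) because
$D'((C/(u))[1-t])$ is concentrated in degree $2-t\le0$. So by repetition we may
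assume $t=1$.

The ring $C/(u)$ has codimension $c$. By $(2.2)$, for each $j$ there is a reduced
complete intersection quotient $C_j$ of $R$, of codimension $c-1$, that maps onto
$C/(u)$. Choose one more, $C_*$, that maps onto $R_V$. Making the choices in turn,
we can arrange that no two of these have a common component, and that none has a
component in $\Sigma$. The composite
$\bigoplus_jC_j(a_j)[-1]\to K$ with $\beta$ is surjective on $H^1$, so its cone in
$D^b(R)$ is a module $U$. There is an exact sequence
\[
0\rightarrow H^0(K)\rightarrow U\rightarrow\textstyle\bigoplus_jC_j(a_j)\rightarrow
H^1(K)\rightarrow0.
\]
By (3) and the triangle $K\to U\to\bigoplus_jC_j(a_j)\to K[1]$, the complex $D'U$
has no cohomology in positive degrees. Hence $U$ is CM of codimension $c-1$.

The module $U\oplus C_*$ has length one at each of its minimal primes, and $\fp$ is
the only one of them lying in $\Sigma$. Repeated use of $(2.3)$b embeds it in a
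cyclic CM module $R_Y(a)$ with the same two properties. Thus $Y$ is reduced.
Finally, $I_Y$ kills $C_*$, so $I_Y\subseteq I_V$.

\bigskip
\noindent{\em Proof of $(4.1)$.} Assume (iii). For a nonregular prime $\fp$ of
height $c-1$ and a form $g\notin\fp$, let $\delta(\fp,g)$ be the class of
$R/(\fp,g)$. We claim these classes generate the kernel of
$G_{\rm reg}\to G^{c-1}$. The localization sequence \cite[\S5]{Q} is
\[
\textstyle\bigoplus_\fp k(V(\fp))^*\stackrel{\partial}{\rightarrow}G(\cM_{\rm reg})
\rightarrow G(\cM^{c-1})\rightarrow\bigoplus_\fp\ZZ\rightarrow0,
\]
where $\fp$ runs over these primes, and
$\partial(g/g')=\pm(\delta(\fp,g)-\delta(\fp,g'))$ for forms of equal degree.
Suppose $x\in G(\cM_{\rm reg})$ maps to $(1-h^{-1})y$. Write $y$ as the image of
some $y_0\in G(\cM_{\rm reg})$ plus $\sum n_\fp[R/\fp]$, and choose linear forms
$\ell_\fp\notin\fp$. Then
$x-(1-h^{-1})y_0-\sum n_\fp\delta(\fp,\ell_\fp)$ maps to zero, so it is in the
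image of $\partial$. This proves the claim.

Next we show that one elementary $G$-biliaison can add any given $\delta(\fp,g)$ to
the class of a subscheme in $G_{\rm reg}$. Take $Y\supseteq V$ as in $(4.4)$, with
$\Sigma=\Sing X\cup V(g)$. Then $g$ is a nonzerodivisor on $R_Y$. Define $V_1$ by
the ideal $I_Y+gI_V$. The exact sequence
\[
0\rightarrow R_V(-\deg g)\rightarrow R/(I_Y+gI_V)\rightarrow R_Y/(g)\rightarrow0
\]
shows that this ideal is unmixed of height $c$. As
$I_{V_1,Y}\cong I_{V,Y}(-\deg g)$ and $Y$ is reduced, $V$ and $V_1$ differ by an
elementary $G$-biliaison.

To compute the class of $R_Y/(g)$, consider modules $N\in\cM^{c-1}$ with
$N/gN\in\cM^c$. The function $N\mapsto[N/gN]-[0:_Ng]\in G_{\rm reg}$ is additive on
exact sequences of such modules, and vanishes on those in $\cM_{\rm reg}$. The
kernel of $R_Y\to R/\fp$ lies in $\cM_{\rm reg}$. Hence
$[R_Y/(g)]=\delta(\fp,g)$, and so $[R_{V_1}]=[R_V]+\delta(\fp,g)$.

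By the claim, $[R_V]+\sum\delta(\fp_i,g_i)=[R_{V'}]+\sum\delta(\fp_j',g_j')$ in
$G_{\rm reg}$, for suitable finite sums. So after $G$-biliaisons on both sides we
may assume $[R_V]=[R_{V'}]$ in $G_{\rm reg}$. By $(1.1)$ the deficiency complexes
still agree up to twist, and $(4.3)$ gives (i).

\bigskip
We now determine the values of the invariants. Call $\Delta\in D^b(R)$ {\em
admissible} if $H^i(\Delta)=0$ for $i\le c$ and $H^i(\Delta)\in\cM^{i+1}$ for $i>c$.
By the facts recalled in \S1, a module $M\in\cM^c$ has all its associated primes of
height $c$ if and only if $\Delta(M)$ is admissible. In the case of curves, an
admissible complex is an arbitrary module of finite length, placed in degree $n$.

\head{Theorem 4.5.} {\em Let $X$ be a normal {\em ACM} scheme and let $3\le c\le n$.
The map $V\mapsto(\Delta(V),[V])$ induces a bijection from the set of $G$-biliaison
classes of codimension $c$ subschemes of $X$ onto}
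\[
\{\mbox{\em admissible complexes, up to isomorphism and twist}\}\times K^c(X).
\]

\pf By $(4.1)$ only surjectivity remains. Let $\Delta$ be admissible and let
$\gamma\in K^c(X)$. By $(1.2)$ we may regard $\Delta$ as a complex over a complete
intersection quotient $C$ of $R$ of codimension $c$. Take a free resolution of
$\Delta[c]$ over $C$, and let $P$ be its subcomplex of terms in degrees $\ge0$.
Then $D_CP$ is represented by a complex in degrees $\le0$. Admissibility gives
$\Ext^a_C(H^b(P),\omega_C)=0$ for $a<b$, so $D_CP$ has no cohomology in negative
degrees. Thus $M_0=D_CP$ is a module, and $\Delta(M_0)\cong\Delta$.

Every element of $K^c(X)$ is the class of a CM module of codimension $c$. Indeed,
any $N\in\cM^c$ is a module over a complete intersection of codimension $c$. Its
$j$-th syzygy over that ring has class $(-1)^j[N]$, and is MCM for $j\gg0$. So
there is a CM module $M_1$ of codimension $c$ with class $\gamma-[M_0]$.

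The module $M_0\oplus M_1\oplus C$ is nonzero and has the invariants $\Delta$ and
$\gamma$. A CI-extension in codimension $c$ changes neither invariant. By $(2.3)$a
we reach a nonzero cyclic module $(R/I)(a)$ with these invariants. Since $\Delta$
is admissible, $I$ is unmixed of height $c$, and it defines the required subscheme.

\section{Applications, I: Chow groups}

Let $CH^j(X)=CH_{n-j}(X)$ be the group of cycles of codimension $j$ modulo rational
equivalence, and put
\[
\CH^j(X)=CH^j(X)/H\cdot CH^{j-1}(X).
\]
For $j\ge c$, let $F^j\subseteq K^c(X)$ be the subgroup generated by $\cM^j$.

\head{Proposition 5.1.} {\em We have $F^c=K^c(X)$ and $F^{n+1}=0$. For
$c\le j\le n$ there is a surjection $\CH^j(X)\to F^j/F^{j+1}$ whose kernel is a
torsion group. For $j=c$ it is an isomorphism.}

\pf If $x$ is a closed point, then $[k]=[R/I_x]-[(R/I_x)(-1)]=0$. So $F^{n+1}=0$.

The group $\CH^j(X)$ is the group of cycles of codimension $j$, modulo the cycles of
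the rings $R_W/(g)$, where $W$ is a subvariety of codimension $j-1$ and $g\ne0$ is
a form on $W$. Each $R_W/(g)$ has class zero in $G^{c-1}$. So sending a subvariety
to the class of its coordinate ring gives the stated surjection.

The Riemann--Roch transformation $\tau$ of \cite[18.3]{F} satisfies
$\tau({\mathcal F}(1))=e^H\cdot\tau({\mathcal F})$, and $\tau({\mathcal O}_W)$ is
$[W]$ plus terms of higher codimension. It therefore induces maps
$F^j/F^{j+1}\to\CH^j(X)\otimes{\mathbb Q}$. Their composites with our surjections
are the natural maps, so the kernels are torsion.

For $j=c$, forget the gradings. If a combination of modules of codimension $\ge c$
vanishes in the Grothendieck group of modules of codimension $\ge c-1$, then its
codimension $c$ cycle is rationally equivalent to zero \cite[\S7, 5.14]{Q}. So the
cycle map $K^c(X)\to CH^c(\operatorname{Spec}R)$ is well defined. Its target is
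$\CH^c(X)$ \cite[2.6.3]{F}, and it gives the inverse of our surjection.

\head{Corollary 5.2.} {\em For $c\ge3$, the $G$-biliaison classes of {\em ACM}
subschemes of codimension $c$ on $X$ correspond bijectively to the elements of
$K^c(X)$. The following conditions are equivalent.}
\begin{itemize}
\item[(i)] (Gaeta's theorem) {\em These subschemes form a single class.}
\item[(ii)] (Rao's theorem) {\em The class of every subscheme $V$ of codimension $c$
is determined by $\Delta(V)$ up to twist.}
\item[(iii)] $K^c(X)=0$.
\end{itemize}
{\em They hold if $\CH^j(X)=0$ for all $j\ge c$. Conversely, they imply that
$\CH^c(X)=0$ and that $\CH^j(X)$ is a torsion group for $j>c$.}

\pf Combine $(4.5)$ and $(5.1)$.

\head{Theorem 5.3.} {\em Let $X$ be a normal {\em ACM} scheme of dimension $\ge3$.
The cycle map is a bijection from the set of $G$-biliaison classes of zero-schemes
on $X$ onto $CH_0(X)/H\cdot CH_1(X)$.}

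\pf Zero-schemes are ACM, and $K^n(X)=\CH^n(X)$ by $(5.1)$. Now apply $(5.2)$.

\head{Corollary 5.4.} {\em Let $X$ be a nonsingular complex hypersurface of degree
$d$ and dimension $n\ge3$. If $d\le n+1$, all zero-schemes on $X$ are equivalent
for $G$-biliaison. If $d\ge n+2$, they form infinitely many classes.}

\pf If $d\le n+1$, then $X$ is Fano, so $CH_0(X)=\ZZ$, and $X$ contains a line.
Hence $\CH^n(X)=0$.

Let $d\ge n+2$, and let $X'$ be a hyperplane section. The group $\CH^n(X)$ maps onto
$CH_0(X\setminus X')$. This last group is nonzero, because $X$ has a nonzero
holomorphic $n$-form \cite[10.17]{V}. It is also divisible, being generated by
images of Picard groups of nonsingular affine curves. So it is infinite.

\head{Remark 5.5.} Two distinct points form an arithmetically Gorenstein scheme, so
all points of $X$ are in one Gorenstein liaison class. For $d\ge n+2$ they are not
all in one biliaison class, since their classes generate a group with a nonzero
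divisible quotient. Thus the classification above differs from the classification
for Gorenstein liaison, even on a hypersurface.

\section{Applications, II: Some classical varieties}

In $(6.1)$--$(6.3)$ we assume $3\le c\le n$.

\head{Proposition 6.1.} {\em Let $X$ be $\PP^n$ or a nonsingular rational normal
scroll. Two subschemes of codimension $c$ are equivalent for $G$-biliaison on $X$
if and only if their deficiency complexes are isomorphic up to twist. In
particular, the {\em ACM} subschemes of codimension $c$ form one class, and for
$n\ge4$ curves are classified by their Rao modules up to twist.}

\pf On $\PP^n$ the group $CH^j$ is generated by $H^j$. On a scroll with fiber class
$F$ it is generated by $H^j$ and $H^{j-1}F$. In both cases $\CH^j=0$ for $j\ge2$,
and $(5.2)$ applies.

\bigskip
A $G$-biliaison is an even Gorenstein liaison \cite[3.6]{GDB}. So the case
$X=\PP^n$, together with the classical theorems in codimension two, answers the two
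problems of \cite{H} mentioned in the introduction affirmatively.

\head{Example 6.2.} Let $X$ be the Segre variety $\PP^a\times\PP^b$, with $a\le b$.
Its Chow ring modulo $H$ is $\ZZ[x]/(x^{a+1})$. By $(5.1)$, the ACM subschemes of
codimension $c>a$ form one class. For $c\le a$ their classes are indexed by
$\ZZ^{a-c+1}$.

\head{Proposition 6.3.} {\em On the $e$-uple embedding $X$ of $\PP^n$ there are
exactly $e^{n-c+1}$ $G$-biliaison classes of codimension $c$ with any given
admissible deficiency complex, taken up to twist.}

\pf We have $\CH^j(X)=\ZZ/e\ZZ$ for $c\le j\le n$, so $K^c(X)$ has at most
$e^{n-c+1}$ elements. The Grothendieck group of $\PP^n$ is
$\Lambda=\ZZ[\sigma]/(\sigma^{n+1})$, where $\sigma$ is the class of a hyperplane,
and the sheaves of codimension $\ge j$ generate $\sigma^j\Lambda$. The operator
$1-h^{-1}$ is multiplication by $1-(1-\sigma)^e=\sigma u$, where
$u\equiv e \pmod\sigma$. So $K^c(X)$ maps onto $\sigma^c\Lambda/u\sigma^c\Lambda$.
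This group has order $e^{n-c+1}$, because $u$ acts on $\sigma^c\Lambda$ by a
triangular matrix of size $n-c+1$ with diagonal entries $e$. The result follows
from $(4.5)$.

\head{Remark 6.4.} The main theorem is false in codimension two. On the Veronese
surface $CH_0/H\cdot CH_1$ has two elements, whereas zero-schemes form infinitely
many biliaison classes \cite[5.6]{CH}. Our proof uses $c\ge3$ to replace one
hypersurface by another in $(3.4)$. In codimension two the ambient scheme is fixed,
and we do not obtain a classification there.

\end{document}
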